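\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1.4in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{notn}{Notation}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\G}{\mathbf{G}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
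\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}

\title{Abelian Varieties over $\overline{\mathbb{F}}_p$ Isogenous to No Jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $g \geq 9$. We show that for all but finitely many primes $p$ there are abelian varieties of dimension $g$ over $\Fpbar$ which are not isogenous to any Jacobian. For these $g$ and $p$ this answers the question of Katz and Oort over $\Fpbar$, the only algebraically closed fields for which it remained open. More generally, a subvariety of $\mathcal{A}_g$ of dimension less than $\lfloor (g+1)^2/4 \rfloor$ misses an isogeny class once $p$ is large in terms of $g$ and its degree. For a positive density set of primes we also find abelian varieties over $\Fpbar$ on which every curve has genus greater than $(g-1)^2/12$. The proofs attach a horizontal Borel subgroup to a curve in a Newton stratum, and then apply functional transcendence in characteristic zero.
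\end{abstract}

\tableofcontents

\section{Introduction}

When $g \geq 4$ the Torelli locus is a proper subvariety of the moduli space $\mathcal{A}_g$ of principally polarized abelian varieties, and the abelian varieties isogenous to a Jacobian are confined to a countable union of proper subvarieties. Over a countable field it is far from clear that such a union misses any point at all. Katz and Oort asked whether it does over $\overline{\QQ}$, and Chai and Oort \cite{CO} posed the question over every algebraically closed field.

The answer is yes over $\overline{\QQ}$, by work of Chai--Oort and Tsimerman \cite{CO,Tsi12} and, by another method, of Masser--Zannier \cite{MZ}. It is also yes over $\overline{\mathbb{F}_p(t)}$, by Shankar--Tsimerman \cite{ST21}. This leaves the fields $\Fpbar$. There a statement for prime-to-$p$ Hecke orbits is proven in \cite{ST21}, but for unrestricted isogenies we know of no earlier example, for any $g$ and $p$. Indeed, Shankar and Tsimerman \cite[\S2]{ST18} conjecture that the answer is \emph{no} when $g = 4$, and that every ordinary abelian variety over $\Fpbar$ of dimension at most $9$ is isogenous to a Jacobian. They also remark that other Newton strata suggest the opposite, unless these strata meet the Torelli locus in excess dimension. (Non-ordinary points were already used in \cite[\S4]{CO}, for curves in a product of two modular curves.)

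A way to control excess intersections in large characteristic was introduced by Urbanik \cite{UrbA,UrbB}. The conjugate filtration is horizontal, so along a Bruhat stratum the Hodge filtration moves inside a Schubert variety. If this happens too often modulo infinitely many primes, it contradicts the Ax--Schanuel theorem over $\CC$. In this way \cite{UrbB} shows that positive-dimensional unlikely intersections with Bruhat strata are not Zariski dense. Urbanik and Yang \cite[Thm.~1.6]{UY} prove the analogous statement for the supersingular locus of the Torelli locus when $g \geq 16$.

Neither result bears directly on the Katz--Oort question, since Bruhat strata are not stable under isogeny and the supersingular locus is a single isogeny class. In this paper we carry Urbanik's strategy over to Newton strata containing infinitely many isogeny classes, and we deal with the exceptional special loci that such arguments leave behind.

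\begin{notn}
We write $k = \Fpbar$. Isogenies and endomorphisms are taken over $k$ and need not respect polarizations.
\end{notn}

\subsection{The Moduli Setting}
\label{modulisec}

We begin with the case of Jacobians.

\begin{thm}
\label{jacthm}
Let $g \geq 9$. For all but finitely many primes $p$, there are infinitely many isogeny classes of simple abelian varieties of dimension $g$ over $\Fpbar$ which contain no Jacobian.
\end{thm}

Being simple, these abelian varieties are not isogenous to Jacobians of stable curves either. All that we use about the Torelli locus is its dimension, and one can even treat subvarieties given only in characteristic $p$. Fix a projective embedding over $\ZZ[1/3]$ of the moduli scheme $\mathcal{A}_{g,3}$ with level three structure.

\begin{thm}
\label{degthm}
For all $g, \delta \geq 1$ there exists $p_0$ with the following property. If $p > p_0$ and $Z \subset \mathcal{A}_{g,3,k}$ is an irreducible subvariety of degree at most $\delta$ with $\dim Z < \lfloor (g+1)^2/4 \rfloor$, then infinitely many isogeny classes of $g$-dimensional abelian varieties over $k$ contain no point of $Z$.
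\end{thm}

The heuristic of \cite[\S2]{ST18} predicts that $Z$ misses an isogeny class when $\dim Z < g(g+1)/4$. That heuristic concerns ordinary classes, whereas the classes we find are close to supersingular.

Every abelian variety is a quotient of some Jacobian, and one can ask how large the genus must be. Over $\overline{\QQ}$, Tsimerman \cite{Tsi23} shows that for $g \geq 4$ it can be forced to exceed $2g-1$. We obtain a quadratic bound over finite fields.

\begin{thm}
\label{genusthm}
For each $g \geq 1$ there is a set of primes $p$ of positive density for which the following holds. There are infinitely many isogeny classes of simple $g$-dimensional abelian varieties $A$ over $\Fpbar$ such that every irreducible curve on $A$ has geometric genus greater than $(g-1)^2/12$.
\end{thm}

\begin{rem}
The finite sets of excluded primes come from Noetherian arguments, and we do not bound them. We therefore do not answer the Katz--Oort question for any named prime, and we say nothing about Jacobians when $4 \leq g \leq 8$.
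\end{rem}

\subsection{The Setting of General Families}
\label{familysec}

The results above follow from two finiteness theorems, for which we need some terminology. Let $\xi$ be a symmetric Newton polygon with slopes $0 \leq \lambda_1 \leq \cdots \leq \lambda_{2g} \leq 1$. Put
\[ \xi(i) = \lambda_1 + \cdots + \lambda_i, \qquad c(\xi) = \sum_{i=1}^{g} \lceil \xi(i) \rceil . \]
The number $c(\xi)$ is the codimension of the Newton stratum of $\xi$ in $\mathcal{A}_g$ \cite{Oort}, although we will not use this.

\begin{defn}
\label{xidef}
Let $m = 2d+1$ be the largest odd integer with $m \leq g$. We write $\xi_g$ for the polygon with slopes $d/m$ and $(d+1)/m$, each of multiplicity $m$, together with the slope $1/2$ of multiplicity two if $g$ is even.
\end{defn}

For $1 \leq i \leq g$ the integer $\lceil \xi_g(i) \rceil$ equals $\lceil i/2 \rceil$, except at $i = m$, where it is smaller by one. Hence
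\begin{equation}
\label{cxig}
c(\xi_g) = \lfloor (g+1)^2/4 \rfloor - 1 .
\end{equation}

\begin{defn}
Let $E \subset \overline{\QQ}$ be a number field. A $g$-dimensional abelian variety $A$ over $k$ is \emph{$E$-generic} if $K_A := \End^0(A)$ is a CM field of degree $2g$, and $\Gal(\overline{\QQ}/E)$ induces every permutation of the embeddings $K_A \hookrightarrow \overline{\QQ}$ which commutes with complex conjugation.
\end{defn}

For $E = \QQ$ these are the Weyl CM fields of \cite{CO}. An $E$-generic abelian variety is simple, and the condition becomes stronger as $E$ grows. Every polygon other than the supersingular one carries infinitely many $E$-generic isogeny classes (Lemma \ref{existlem}).

Now let $S \to \cU$ be a morphism of schemes of finite type over $\ZZ$ whose fibres have dimension at most $n$, and let $\cX \to S$ be an abelian scheme. For $u \in \cU(k)$ we write $S_u$ for the fibre above $u$. The main case is $\cU = \Spec \ZZ$.

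\begin{thm}
\label{classthm}
Suppose that $\cX$ has relative dimension $g$. Then there exist a number field $E$ and an integer $p_0$ with the following property. For all $p > p_0$ and $u \in \cU(k)$, only finitely many isogeny classes of $E$-generic abelian varieties with Newton polygon $\xi$ satisfying $c(\xi) \geq n$ occur among the fibres $\cX_s$, $s \in S_u(k)$.
\end{thm}

\begin{thm}
\label{factorthm}
Let $g \geq 3$, and let $m$ be as in Definition \ref{xidef}. Suppose that $n \leq (m^2-1)/4$ and that the fibres of $\cX$ have dimension less than $m(m-1)/4$. Then there exist a number field $E$ and an integer $p_0$ with the following property. For all $p > p_0$ which split completely in $E$ and all $u \in \cU(k)$, only finitely many isogeny classes of $E$-generic abelian varieties with Newton polygon $\xi_g$ occur as isogeny factors of the fibres $\cX_s$, $s \in S_u(k)$.
\end{thm}

The idea of both proofs is that infinitely many isogeny classes would sweep out a curve inside a Newton stratum. In \S\ref{crystalsec} we construct on such a curve a horizontal Borel subgroup which is in very special position with respect to the Hodge filtration. It takes the place of the conjugate filtration in \cite{UrbB}. In \S\ref{horizsec} we use Ax--Schanuel to exclude such subgroups away from a proper closed locus independent of $p$. We then repeat the argument on that locus. The Mumford--Tate group may shrink as we do so, and $E$-genericity is what limits this.

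\section{A Criterion for Curves in Newton Strata}

\subsection{Additional Setup}

\subsubsection{Framed Families}

We keep $\cU$ and $n$ fixed, and regard $\overline{\QQ}$ as a subfield of $\CC$.

\begin{defn}
A \emph{framed family} consists of a ring $\cO = \cO_E[1/N]$ \'etale over $\ZZ$, with $E \subset \overline{\QQ}$ a number field, a smooth affine $\cO$-scheme $T$ with $T_{\CC}$ irreducible, a map $T \to \cU$, and a principally polarized abelian scheme $f : X \to T$, subject to the following conditions.
\begin{itemize}
\item[(F1)] The geometric generic fibre of $X$ is simple, its endomorphisms are defined over $T$, and the centre $E_0$ of $\End^0(X)$ embeds into $E$.
\item[(F2)] Each fibre of $T(\CC) \to \cU(\CC)$ has dimension at most $n$, and the moduli map of $X$ is quasi-finite on it.
\item[(F3)] Let $V$ be the first integral cohomology of a Hodge generic complex fibre, and let $\G \subset \GL(V_{\QQ})$ be its Mumford--Tate group. Then $\G(\QQ)$ contains the monodromy. The closure of $\G$ over $\ZZ[1/N]$, also denoted $\G$, is reductive and splits over $\cO$. The class of Hodge cocharacters contains a cocharacter $\mu$ defined over $\cO$. It acts on $V$ with weights $0$ and $1$, and we write $F_\mu$ for the weight one space.
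\item[(F4)] We are given finitely many tensors $s_i$ on $V$ whose stabilizer is $\G$, including a basis of $\End_{\G}(V_{\QQ})$, and a frame $V \otimes \cO_T \simeq R^1 f_* \Omega^{\bullet}_{X/T}$. The frame takes each $s_i$ to its de Rham realization and $F_\mu$ to the Hodge bundle. In this frame the Gauss--Manin connection is $d + \omega$, with $\omega \in \fg \otimes \Omega^1_T$ and $\fg = \Lie \G$.
\end{itemize}
\end{defn}

\begin{lem}
\label{redlem}
Suppose that a dense open subscheme $T^{\circ} \subset T$ has been chosen for every framed family, and let $\cX \to S \to \cU$ be as in \S\ref{familysec}. Then there are finitely many framed families $X_j \to T_j$ and an integer $p_0$ with the following property. For $p > p_0$, $u \in \cU(k)$ and $s \in S_u(k)$, the fibre $\cX_s$ is isogenous to a product of fibres of the $X_j$ at points of $T^{\circ}_{j,u}(k)$.
\end{lem}

\begin{proof}
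By Noetherian induction it suffices to treat a non-empty open subset of $S$, which we may take to be integral. If its generic point has positive characteristic, we simply increase $p_0$. Otherwise let $\Omega$ be an algebraic closure of its function field, and fix an embedding $\overline{\QQ} \subset \Omega$. Write $\cX_{\Omega}$ up to isogeny as a product of simple principally polarized abelian varieties $A_j$, and give each a level three structure.

The map $\Spec \Omega \to \cU$ and the moduli point of $A_j$ define a point $\eta_j$ of $\cU \times \mathcal{A}_{\dim A_j, 3}$. Its residue field has transcendence degree at most $n$ over that of its image in $\cU$. Let $T_j$ be a sufficiently small model of a sufficiently large finite extension of $\kappa(\eta_j)$ inside $\Omega$. Then (F1)--(F3) hold. By Deligne's theorem on absolute Hodge classes \cite{Del82}, the flat de Rham realizations of the $s_i$ are defined over $\overline{\QQ}$. The frames in (F4) thus form a torsor over $T_{j,\overline{\QQ}}$ under the stabilizer of $F_\mu$ in $\G$. This torsor has a section after a further finite extension and shrinking, and $\omega$ takes values in $\fg$ because the $s_i$ are flat.

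The isogeny $\cX_{\Omega} \to \prod A_j$ now spreads out over a dominant $S$-scheme $S'$ of finite type with $\cU$-morphisms $S' \to T_j^{\circ}$. The image of $S'$ contains the desired open subset.
\end{proof}

\subsubsection{Frobenius}

Let $K$ be a separable closure of $k(t)$, and let $R$ be the completed strict henselization of $W(k)[t]_{(p)}$. This is a complete discrete valuation ring with uniformizer $p$ and residue field $K$. It carries the Frobenius lift $\phi$ with $\phi(t) = t^p$ and the derivation $\partial = d/dt$. Put $L = R[1/p]$ and $L_0 = W(k)[1/p]$.

Fix a framed family. If $u \in \cU(k)$ and $C \subset T_u$ is an integral curve, a choice of separating element identifies $K$ with a separable closure of $k(C)$. We obtain a point $z \in T(K)$, which we call \emph{the generic point of $C$}. Its derivative $\partial z$ is a non-zero tangent vector which is vertical for $T \to \cU$.

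Lift $z$ to $\tilde z \in T(R)$. The frame identifies the value on $R$ of the Dieudonn\'e crystal of $X_z$ with $V_R$. Its connection is $\partial + \omega_z$, where $\omega_z = \omega(\partial \tilde z) \in \fg_R$, and its Frobenius is $b\phi$ for some $b \in \GL(V_L)$. The compatibility $(\partial + \omega_z) \circ b\phi = p t^{p-1}\, b\phi \circ (\partial + \omega_z)$ reads
\begin{equation}
\label{frobconn}
\omega_z = -\partial(b)\, b^{-1} + p\,t^{p-1} \Ad(b)\, \phi(\omega_z) .
\end{equation}
Let $V^+ \supset V_R$ be the lattice such that $pV^+$ is the preimage in $V_R$ of the Hodge subspace of $V_K$. The kernel of Frobenius modulo $p$ is the Frobenius twist of the Hodge subspace, and therefore
\begin{equation}
\label{strongdiv}
b\phi(V^+) \ \text{ spans } \ V_R .
\end{equation}

\begin{lem}
\label{tensorlem}
We have $b \in \G(L)$. Moreover, if $s \in T(\mathbb{F}_q)$, the Frobenius eigenvalues of $X_s$ are the eigenvalues of an element of $\G(\overline{\QQ}_p)$.
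\end{lem}

\begin{proof}
By the theorem of Blasius and Wintenberger \cite{Bla}, the de Rham realization of a Hodge tensor on an abelian variety with good reduction over a number field is fixed by crystalline Frobenius. Each point of $T(k)$ lifts to an algebraic point unramified at $p$. The difference between $s_i$ and its image under Frobenius is thus a flat section of an isocrystal which vanishes at every closed point, and so is zero (cf.\ \cite[\S1.5]{Kis}). Hence $b$ fixes the $s_i$. In the same way, the Frobenius at a lift of $s$ to $W(\mathbb{F}_q)$ is $b_s\phi$ with $b_s \in \G(W(\mathbb{F}_q)[1/p])$. Its linear power $b_s \phi(b_s) \phi^2(b_s) \cdots$ lies in the same group.
\end{proof}

\subsection{Horizontal Borel Subgroups}
\label{horizsec}

We continue with a fixed framed family. Let $\mathbf{P} \subset \G_{\cO}$ be the stabilizer of $F_\mu$, and let $\check D = \G/\mathbf{P}$. This is a product of flag varieties $\check D_\Psi$ indexed by the irreducible components $\Psi$ of the root system of $\G$. Each $\Psi$ belongs to one $\QQ$-simple factor of $\G^{\mathrm{ad}}$. Let $\cB$ be the $\cO$-scheme of Borel subgroups of $\G$. For a field-valued point $\B$ of $\cB$, the Bruhat cell $\B \cdot F_\mu \subset \check D$ is a product of cells in the $\check D_\Psi$.

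\begin{defn}
We say that $\B$ is \emph{deep} if to each $\QQ$-simple factor of $\G^{\mathrm{ad}}$ there belongs some $\Psi$ for which this cell has codimension at least $n$ in $\check D_\Psi$.
\end{defn}

The $\mathbf{P}$-orbits on $\cB$ are finitely many locally closed $\cO$-subschemes. Whether $\B$ is deep depends only on the orbit containing it, and not on the characteristic.

The tangent space of $\cB$ at $\B$ is $\fg/\Lie \B$. We call a tangent vector $(v,v')$ to $T \times_{\cO} \cB$ at $(z,\B)$ \emph{horizontal} if
\[ \kappa(v,v') := v' + \omega(v) \in \fg/\Lie \B \]
vanishes. Given $z \in T(K)$, a Borel subgroup $\B \subset \G_K$ is \emph{horizontal over $z$} if $\partial(z,\B)$ is horizontal. If $\B = h\B_0h^{-1}$ with $\B_0$ defined over $k$, this means that
\begin{equation}
\label{horizeq}
\Ad(h^{-1})\,\omega(\partial z) + h^{-1}\partial h \in \Lie \B_0 .
\end{equation}

We will use the following two results on a polarized integral variation of Hodge structure over a smooth connected complex variety $Y$. Let $\mathbf{H}$ be its connected algebraic monodromy group.
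\begin{itemize}
\item[-] The group $\mathbf{H}$ is a normal $\QQ$-subgroup of the derived generic Mumford--Tate group, and a local period map takes values in a single $\mathbf{H}(\CC)$-orbit $\check D_{\mathbf{H}}$ (the theorem of the fixed part, see \cite{And}).
\item[-] If $Z \subset \check D_{\mathbf{H}}$ is an algebraic subvariety, then an irreducible analytic germ in $Y$ which is mapped into $Z$ by a local period map, and has dimension greater than $\dim Y - \operatorname{codim} Z$, is not Zariski dense in $Y$. This is the Ax--Schanuel theorem \cite[Thm.~1.1]{BT} applied to $Y \times Z$.
\end{itemize}

The next proposition is a first-order variant of the jet argument of \cite[Prop.~5.8]{UrbA}.

\begin{prop}
\label{transferprop}
There is a dense open subscheme $T^{\circ} \subset T$ with the following property. For every prime $p$, every $u \in \cU(k)$ and every integral curve $C \subset T^{\circ}_u$, no deep Borel subgroup is horizontal over the generic point of $C$.
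\end{prop}

\begin{proof}
Consider all pairs $(z,\B)$, in all characteristics, where $z$ is the generic point of a curve in some $T_u$ and $\B$ is deep and horizontal over $z$. We must show that the points $z$ are not Zariski dense in $T$. Suppose that they are. Then for some deep $\mathbf{P}$-orbit $\Sigma \subset \cB$, the Zariski closure of the pairs lying in $T \times_{\cO} \Sigma$ has an irreducible component $\cY$ dominating $T$. Give $\cY$ its reduced structure, and shrink it so that $\Omega^1_{\cY/\cU}$ is locally free.

The map $\kappa$ restricts to a map of vector bundles on $\cY$ whose source is the dual of $\Omega^1_{\cY/\cU}$. If $(z,\B)$ is one of our pairs and lies on $\cY$, then it is a $K$-point of $\cY$, and $\partial(z,\B)$ is a non-zero vector in the kernel of this map. Such points are dense, so the map has a kernel at the generic point of $\cY$, which has characteristic zero. After shrinking again, $\cY_{\CC}$ is smooth and carries a nowhere vanishing vector field which is horizontal and tangent to the fibres over $\cU$.

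Integrate this vector field from a point of $\cY(\CC)$ whose image in $T(\CC)$ is Hodge generic. We get a holomorphic arc $(\sigma, \B_\sigma) : \Delta \to T(\CC) \times \Sigma(\CC)$ on a disc. The arc $\sigma$ lies in one fibre of $T(\CC) \to \cU(\CC)$. It is non-constant, because a horizontal vector is determined by its projection to $T$. Along $\sigma$, the frame (F4) differs from a flat Betti frame by a holomorphic map $\Delta \to \G(\CC)$. In the Betti frame $\B_\sigma$ is a constant Borel subgroup $\B_1$, by horizontality. Its position relative to the Hodge filtration is constant as well. Hence the period map sends $\sigma$ into a single $\B_1$-orbit $\prod_\Psi Z_\Psi \subset \check D_{\CC}$, and to each $\QQ$-simple factor of $\G^{\mathrm{ad}}$ there belongs some $\Psi$ with $\operatorname{codim} Z_\Psi \geq n$.

Let $Y$ be the smooth locus of the Zariski closure of $\sigma(\Delta)$. By (F2) we have $1 \leq \dim Y \leq n$. All but countably many points of the arc are Hodge generic in $T(\CC)$. We may thus assume that the arc lies in $Y$, and the generic Mumford--Tate group of $Y$ is $\G$. The period map of $Y$ is non-constant by (F2), so the monodromy group $\mathbf{H}$ of $Y$ is non-trivial. Its image in $\G^{\mathrm{ad}}$ is then a non-empty product of $\QQ$-simple factors, and $\check D_{\mathbf{H}}$ is the product of the corresponding $\check D_\Psi$ with a point. It follows that $Z = \check D_{\mathbf{H}} \cap \prod_\Psi Z_\Psi$ has codimension at least $n$ in $\check D_{\mathbf{H}}$. The arc has dimension $1 > \dim Y - \operatorname{codim} Z$ and is Zariski dense in $Y$. This contradicts Ax--Schanuel.
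\end{proof}

\subsection{Crystals over a Curve}
\label{crystalsec}

We now construct horizontal Borel subgroups. Fix $p \nmid N$ such that $\G_{\ZZ_p}$ is split, and let $\T \subset \G_{\ZZ_p}$ be a split maximal torus with cocharacter lattice $X_*$. Let $\mu' \in X_*$ be conjugate to $\mu$ and let $w$ be an element of the Weyl group. We write $\nu \in X_* \otimes \QQ$ for the average of the $w^i\mu'$. Every root takes the value $-1$, $0$ or $1$ on $\mu'$. For a component $\Psi$ of the root system, let $n_-$, $n_0$ and $n_+$ be the numbers of roots $\alpha \in \Psi$ with $\alpha(\mu') = 1$ for which $\alpha(\nu)$ is negative, zero and positive. We set
\[ c_\Psi(\mu',w) = n_- + \tfrac12 n_0 + \tfrac12 \rk\big(w - 1 \mid \QQ\Psi\big) . \]

\begin{prop}
\label{keyprop}
For every $z \in T(K)$ there exist $\mu'$ and $w$ as above, and a Borel subgroup $\B \subset \G_K$ horizontal over $z$, such that:
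\begin{itemize}
\item[(i)] for each $\G$-stable subspace $V' \subset V_{\QQ_p}$, the slopes of $b\phi$ on $V'_L$ are the numbers $\chi(\nu)$, where $\chi$ runs over the weights of $V'$ with multiplicity;
\item[(ii)] for each $\Psi$, the factor of $\B \cdot F_\mu$ in $\check D_\Psi$ has codimension at least $c_\Psi(\mu',w)$.
\end{itemize}
\end{prop}

The decomposition used in Step 3 below comes from the theory of affine Deligne--Lusztig varieties. It appears as the semi-modules of \cite{dJO,Vie} and as the orbits studied in \cite{GHKR}. The term $\rk(w-1)$ plays the role of the defect of \cite{Kot06}.

\begin{proof}
A change of frame by $h \in \G(L)$ replaces $(b,\omega_z)$ by
\[ \big(h^{-1} b\, \phi(h),\ \Ad(h^{-1})\,\omega_z + h^{-1}\partial h\big) \]
and preserves \eqref{frobconn}. We keep the same letters after each such change.

\medskip
\noindent\emph{Step 1: a normal form for $b$.} We use two standard facts about $\phi$-modules over $L$ (see \cite[\S2]{Katz} and \cite[Ch.~14]{Ked}). First, each has a unique increasing filtration with isoclinic graded pieces of increasing slopes, and this filtration is exact and compatible with tensor operations. Second, as $K$ is separably closed, base change is an equivalence from isocrystals over $L_0$ to direct sums of isoclinic $\phi$-modules over $L$.

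The slope filtrations of $b\phi$ on the representations of $\G$ are split by a rational cocharacter $\nu$ of $\G_L$ \cite[IV.2]{Saa}. After a change of frame we have $\nu \in X_* \otimes \QQ$. Let $\M$ be the centralizer of $\nu$. Let $\N$ be the unipotent group whose roots are those with $\alpha(\nu) < 0$, and put $\mathfrak{n} = \Lie \N$. Both $b\phi$ and $\phi$ preserve the filtration, so $b \in \N(L)\, b_{\M}$ with $b_{\M} \in \M(L)$. On any representation of $\M$, the operator $b_{\M}\phi$ is isoclinic of slope $a$ on the subspace where $\nu$ has weight $a$. By the second fact and Steinberg's theorem $H^1(L_0,\M) = 1$, a change of frame in $\M(L)$ makes $b_{\M}$ an element of $\M(L_0)$. It is basic in $\M$, with Newton point $\nu$.

Let the extended affine Weyl group $X_* \rtimes W_{\M}$ act on $X_* \otimes \mathbb{R}$, with $p^\lambda := \lambda(p)$ acting as translation by $\lambda$. Each basic class in $\M(L_0)$ is represented by a lift $\dot x \in \M(\QQ_p)$ of an element $x$ of this group which stabilizes an alcove of $\M$ (\cite[\S5]{Kot85}, \cite[\S7]{GHKR}). After one more change of frame we therefore have $b \in \N(L)\,\dot x$. Let $e$ be a point of the alcove which maps to its barycentre modulo the centre of $\M$. Then $x(e) - e$ is central, so it is the Newton point of $x$:
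\begin{equation}
\label{xe}
x(e) = e + \nu, \qquad \text{and } \alpha(e) \notin \ZZ \text{ for all roots } \alpha \text{ of } \M .
\end{equation}

\medskip
\noindent\emph{Step 2: the connection.} In this frame $\partial(b)\,b^{-1} \in \mathfrak{n}_L$. By \eqref{frobconn}, the image of $\omega_z$ in $(\fg/\mathfrak{n})_L$ is fixed by $p\,t^{p-1}\Ad(b)\phi$. The slopes of $\Ad(b)\phi$ on $\fg/\mathfrak{n}$ are non-negative, so the iterates of this operator tend to zero. Hence $\omega_z \in \mathfrak{n}_L$.

\medskip
\noindent\emph{Step 3: return to an integral frame.} Let $I \subset \M(L)$ be the Iwahori subgroup generated by $\T(R)$ and the root subgroups $U_\alpha(p^{\lceil \alpha(e) \rceil}R)$, for $\alpha$ a root of $\M$. Put
\[ J = \N(L)\, I, \qquad \mathfrak{j} = \mathfrak{n}_L \oplus \Lie \T_R \oplus \bigoplus_{\alpha(\nu) = 0} p^{\lceil \alpha(e) \rceil} \fg_{\alpha,R} . \]
The group $J$ is stable under $\phi$, is normalized by $\dot x$, and preserves $\mathfrak{j}$. One checks on generators that $j^{-1}\partial j \in \mathfrak{j}$ for $j \in J$. Consequently the conditions
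\begin{equation}
\label{Jcond}
b \in J\dot x, \qquad \omega_z \in \mathfrak{j},
\end{equation}
which hold in the present frame, persist under changes of frame in $J$. They also persist under a change of frame by $p^\lambda$, provided that we replace $(e,\dot x)$ by $(e - \lambda,\, p^{-\lambda}\dot x p^{\lambda})$. This replacement preserves \eqref{xe}.

The Iwasawa decomposition of $\G(L)$ and the Iwahori decomposition of $\M(L)/\M(R)$ give
\begin{equation}
\label{Jdecomp}
\G(L) = \bigsqcup_{\lambda \in X_*} J\, p^\lambda\, \G(R) .
\end{equation}
Let $h \in \G(L)$ be the total change of frame made so far. Applying \eqref{Jdecomp} to $h^{-1}$, we find $j \in J$ and $\lambda \in X_*$ with $hjp^\lambda \in \G(R)$. We may therefore assume that \eqref{Jcond} holds in a frame which differs from the original one by an element $h_0 \in \G(R)$. In particular $\omega_z \in \mathfrak{j} \cap \fg_R$.

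Let $\B_0 \supset \T$ be the Borel subgroup whose roots are those $\alpha$ with
\[ \alpha(\nu) < 0, \qquad \text{or} \qquad \alpha(\nu) = 0 \text{ and } \alpha(e) < 0 . \]
Then $\mathfrak{j} \cap \fg_R$ reduces modulo $p$ to $\Lie \B_{0,K}$. By \eqref{horizeq}, the reduction $\B$ of $h_0\B_0h_0^{-1}$ is horizontal over $z$.

\medskip
\noindent\emph{Step 4: the Hodge filtration.} We have $\B_0(R) \subset J$. By the Bruhat decomposition over $K$, we may modify $h_0$ by an element of $\B_0(R)$ so that the Hodge subspace of $V_K$ becomes $F_{\mu'}$, for some $\mu' \in X_*$ conjugate to $\mu$. Then $V^+ = p^{-\mu'}V_R$, and \eqref{strongdiv} gives $b\,p^{-\mu'} \in \G(R)$. Since $b \in J\dot x$, the disjointness in \eqref{Jdecomp} forces $x(-\mu') = 0$. Thus $x(v) = w(v + \mu')$, where $w \in W_{\M}$ is the linear part of $x$, and \eqref{xe} becomes
\begin{equation}
\label{mainid}
e + \mu' = w^{-1}e + \nu .
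\end{equation}
Averaging over the powers of $w$ shows that $\nu$ is the average of the $w^i\mu'$. This proves (i).

\medskip
\noindent\emph{Step 5: the codimension.} Fix $\Psi$, and let $\Psi_{\M}$ be the set of roots of $\M$ in $\Psi$. The roots occurring in the tangent space of $\check D_\Psi$ at $F_{\mu'}$ are those with $\alpha(\mu') = -1$. The codimension of the $\B_0$-orbit of $F_{\mu'}$ is the number of these which are not roots of $\B_0$. Equivalently, it is the number of roots of $\B_0$ in $\Psi$ with $\alpha(\mu') = 1$. Let $a_1$, $a_2$ and $a_3$ count the $\alpha \in \Psi_{\M}$ with $\alpha(\mu') = 1$ for which
\[ \alpha(e) < -1, \qquad -1 < \alpha(e) < 0, \qquad 0 < \alpha(e), \]
respectively. Then $n_0 = a_1 + a_2 + a_3$, and the codimension is $n_- + a_1 + a_2$.

The function $v \mapsto \sum_{\alpha \in \Psi_{\M}} \max(0, \lfloor \alpha(v) \rfloor)$ is invariant under $W_{\M}$ and under translation by $\nu$. By \eqref{mainid} it takes the same value at $e$ and at $e + \mu'$. In passing from the first point to the second, the terms with $\alpha(\mu') = 1$ increase by $a_3$ in total, and the terms with $\alpha(\mu') = -1$ decrease by $a_1$. So $a_1 = a_3$, and the codimension equals $n_- + \frac12 n_0 + \frac12 a_2$.

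Finally, $a_2$ is the number of hyperplanes $\alpha = 0$, with $\alpha \in \Psi_{\M}$, which separate $e$ from $e + \mu'$. By \eqref{mainid} these are the ones separating $e$ from $w^{-1}e$. Hence $w$ acts on $\QQ\Psi$ as a product of $a_2$ reflections, and $a_2 \geq \rk(w - 1 \mid \QQ\Psi)$. This proves (ii).
\end{proof}

\subsection{The Criterion}

From now on $T^{\circ}$ denotes the open subscheme given by Proposition \ref{transferprop}. Combining that proposition with Proposition \ref{keyprop} gives the following.

\begin{thm}
\label{critthm}
Let $X \to T$ be a framed family, let $p \nmid N$ be such that $\G_{\ZZ_p}$ is split, and let $u \in \cU(k)$. Suppose that $C \subset T^{\circ}_u$ is an integral curve, and let $(\mu',w)$ be attached to its generic point by Proposition \ref{keyprop}. Then there is a $\QQ$-simple factor of $\G^{\mathrm{ad}}$ such that $c_\Psi(\mu',w) < n$ for every $\Psi$ belonging to it. \qed
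\end{thm}

\section{Application to Isogeny Classes}

\subsection{Generic Abelian Varieties}

\begin{lem}
\label{genlem}
Let $A$ be $E$-generic of dimension $g$.
\begin{itemize}
\item[(i)] If $E_0$ embeds into $E$, then $E_0 \otimes K_A$ is a field. If $E_0$ also embeds into $K_A$, then $E_0 = \QQ$.
\item[(ii)] The Frobenius eigenvalues of a model of $A$ over a finite field generate a group of rank $g+1$.
\end{itemize}
\end{lem}

\begin{proof}
The group $\Gal(\overline{\QQ}/E)$ is transitive on the embeddings of $K_A$, so $E \otimes K_A$ is a field. This gives (i), since $E_0 \otimes E_0$ is a domain only when $E_0 = \QQ$.

For (ii) we may enlarge the finite field $\mathbb{F}_q$. By Tate's theorem every power of the Frobenius $\pi$ then generates $K_A$. Let $\pi_1, \bar\pi_1, \ldots, \pi_g, \bar\pi_g$ be its conjugates, and suppose that $q^{a_0}\prod \pi_i^{a_i} = 1$. Applying an automorphism which exchanges $\pi_i$ with $\bar\pi_i$ and fixes the other conjugates, we get $\pi_i^{a_i} = \bar\pi_i^{a_i}$. So $a_i = 0$ for all $i \geq 1$, and then $a_0 = 0$.
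\end{proof}

The next lemma is a variant of the construction of Lenstra and Oort \cite{LO}.

\begin{lem}
\label{existlem}
Let $E$ be a number field, $p$ a prime, and $\xi$ a symmetric Newton polygon which is not supersingular. Then there are infinitely many isogeny classes of $E$-generic abelian varieties over $k$ with Newton polygon $\xi$.
\end{lem}

\begin{proof}
It suffices to find one, since we may then enlarge $E$ to contain the conjugates of its endomorphism field and repeat. For a slope $\lambda < 1/2$ let $r_\lambda$ be its multiplicity in $\xi$, and let $r_{1/2}$ be half the multiplicity of $1/2$.

For monic $P \in \QQ[y]$ of degree $g$, consider the algebras $K_1^+ = \QQ[y]/P(y)$ and $K_1 = \QQ[y]/P(y^2)$. Over a completion of $\QQ$, every quadratic \'etale extension of an \'etale algebra of degree $g$ has this form, and its isomorphism class is locally constant in $P$. By weak approximation we can therefore arrange the following.
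\begin{itemize}
\item[-] At infinity, $K_1^+ \subset K_1$ becomes $\mathbb{R}^g \subset \CC^g$.
\item[-] The prime $p$ is unramified in $K_1$. The primes of $K_1^+$ above $p$ are indexed by the slopes $\lambda \leq 1/2$ of $\xi$ and have degrees $r_\lambda$. They split in $K_1$ as $\mathfrak{p}_\lambda \bar{\mathfrak{p}}_\lambda$ for $\lambda < 1/2$, and are inert for $\lambda = 1/2$.
\item[-] At finitely many other primes, split completely in $E$, the algebra $K_1$ is unramified and the Frobenius elements represent all conjugacy classes of $\{\pm 1\}^g \rtimes S_g$.
\end{itemize}
A proper subgroup of a finite group cannot meet every conjugacy class. So $\Gal(\overline{\QQ}/E)$ acts on the embeddings of $K_1$ through all of $\{\pm 1\}^g \rtimes S_g$, and $K_1$ is a CM field.

For $r$ sufficiently divisible, the ideal $\prod_{\lambda < 1/2} \mathfrak{p}_\lambda^{r(1/2 - \lambda)}$ has a generator $\beta$. Then $\pi = p^{r/2}\bar\beta/\beta$ is a Weil $p^r$-number. Its valuation is $r\lambda$ at $\mathfrak{p}_\lambda$, is $r(1-\lambda)$ at $\bar{\mathfrak{p}}_\lambda$, and is $r/2$ at the inert prime. Since $\xi$ is not supersingular, no power of $\pi$ is real. Any non-real element of $K_1$ generates $K_1$, as one sees by applying automorphisms which exchange a single pair of conjugate embeddings. So every power of $\pi$ generates $K_1$. The local invariants attached to $\pi$ by Honda--Tate theory \cite{Tate} are the slopes times the local degrees, and these are integers. Hence $\pi$ defines an abelian variety of dimension $g$ with geometric endomorphism algebra $K_1$ and Newton polygon $\xi$.
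\end{proof}

\subsection{Fibres}

\begin{lem}
\label{bigMTlem}
Let $X \to T$ be a framed family of relative dimension $g$, defined over $\cO_E[1/N]$. If some fibre of $X$ over some $\Fpbar$ is $E$-generic, then $\G = \GSp_{2g}$.
\end{lem}

\begin{proof}
Let $A$ be such a fibre. Then $\End^0(X)$ embeds into $K_A$, so it equals its centre $E_0$, which is $\QQ$ by Lemma \ref{genlem}(i). Thus $\G$ acts absolutely irreducibly on $V$. By Lemmas \ref{tensorlem} and \ref{genlem}(ii) it has rank at least $g+1$, so over $\CC$ it contains a maximal torus of $\GSp_{2g}$.

The roots of $\GSp_{2g}$ are the differences of distinct weights of $V$. Call two weights equivalent if they are equal or if their difference is a root of $\G$. This is an equivalence relation, because a root of $\GSp_{2g}$ which is a sum of two roots of $\G$ is a root of $\G$. Each class spans a $\G$-stable subspace. So there is only one class, and $\G$ has all the roots.
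\end{proof}

\begin{lem}
\label{symplem}
Suppose that $\G = \GSp_{2g}$, and let $\xi$ be the polygon whose slopes are the $\chi(\nu)$, for $\chi$ a weight of $V$. Then $c_\Psi(\mu',w) \geq c(\xi)$.
\end{lem}

\begin{proof}
We have $n_+ + n_0 + n_- = g(g+1)/2$. The sum of the roots with $\alpha(\nu) > 0$ is $w$-invariant, so it takes the same value on $\mu'$ and on $\nu$. This says that
\[ n_+ - n_- = \sum_{i=1}^{g} (g+1-i)(1 - 2\lambda_i) . \]
Subtracting, we obtain $n_- + \frac12 n_0 = \sum_{i=1}^g (g+1-i)\lambda_i = \sum_{i=1}^g \xi(i)$.

Let $\iota$ be the number of $1 \leq i \leq g$ with $\xi(i) \in \ZZ$. The element $w$ acts on $\QQ\Psi = \QQ^g$ as a signed permutation. The dimension of its fixed space is the number of pairs of distinct opposite $w$-orbits on the $2g$ weights of $V$. The slope of a weight is the average of the integers $\chi(\mu')$ over its orbit, so the size of an orbit is divisible by the denominator of its slope. A slope less than $1/2$, with multiplicity $r$ and denominator $r'$, thus accounts for at most $r/r'$ pairs. The slope $1/2$, with multiplicity $2r$, accounts for at most $\lfloor r/2 \rfloor$ pairs. These bounds add up to $\iota$, so $\rk(w-1) \geq g - \iota$.

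On each segment of $\xi$, the non-zero values of $\lceil \xi(i) \rceil - \xi(i)$ with $i \leq g$ have average $1/2$. Hence $c(\xi) - \sum_{i=1}^g \xi(i) = (g - \iota)/2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classthm}]
Apply Lemma \ref{redlem}, and let $E$ contain the number fields of all the resulting framed families. Suppose that the conclusion fails for some $p > p_0$ and some $u$. Since $E$-generic abelian varieties are simple, there are a framed family $X \to T$ of relative dimension $g$ and a polygon $\xi$ with $c(\xi) \geq n$, such that infinitely many points of $T^{\circ}_u(k)$ have an $E$-generic fibre with polygon $\xi$.

By Lemma \ref{bigMTlem} we have $\G = \GSp_{2g}$, which is split at every prime. The Newton polygon is a constructible function \cite[Thm.~2.3.1]{Katz}, so there is an integral curve $C \subset T^{\circ}_u$ with generic Newton polygon $\xi$. Proposition \ref{keyprop}(i) and Lemma \ref{symplem} give $c_\Psi(\mu',w) \geq n$ for the unique $\Psi$. This contradicts Theorem \ref{critthm}.
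\end{proof}

\subsection{Isogeny Factors}

For isogeny factors the group $\G$ need not be symplectic. We use Satake's classification (\cite{Sat}, \cite[\S1.3]{Del79}). It says that if a minuscule coweight of a simple Lie algebra has exactly two eigenvalues on an irreducible representation $V_1$, then up to isomorphism one of the following holds:
\begin{itemize}
\item[(a)] $V_1$ is the standard representation of $\mathfrak{sl}_r$, $\mathfrak{sp}_{2r}$ or $\mathfrak{so}_{2r}$;
\item[(b)] $V_1$ is $\wedge^j$ of the standard representation of $\mathfrak{sl}_r$ with $2 \leq j \leq r-2$, or a spin or half-spin representation of $\mathfrak{so}_{2r+1}$ or $\mathfrak{so}_{2r}$, and the coweight is plus or minus a coordinate vector.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{factorthm}]
Choose the framed families and $E$ as in the previous proof. Increase $p_0$ so that the ring of integers of each $E_0$ acts on the corresponding $X[p^\infty]$. Suppose that the conclusion fails for some $u$ and some $p > p_0$ split completely in $E$. Then for one of the families $X \to T$, infinitely many points $s \in T^{\circ}_u(k)$ have the property that $X_s$ has an $E$-generic isogeny factor with polygon $\xi_g$. The group $\G_{\ZZ_p}$ is split, and $\rk V < \binom{m}{2}$.

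We first locate the slopes. The isotypic components of $V_{\QQ_p}$ are cut out by the primitive idempotents $\epsilon$ of $E_0 \otimes \QQ_p$, and these also cut out direct factors of $X[p^\infty]$. Let $A$ be the generic factor at $s$, and let $A^r$ be the $A$-isotypic part of $X_s$. By Lemma \ref{genlem}(i) the algebra $E_0 \otimes K_A$ is a field, so it embeds into $\End^0(A^r)$. Hence $E_0 \otimes K_A \otimes \QQ_p$ acts faithfully on the isocrystal of $A^r$. Each slope of $A$ is cut out by an idempotent $\epsilon'$ of $K_A \otimes \QQ_p$, and $\epsilon \otimes \epsilon' \neq 0$. So every $\epsilon X_s[p^\infty]$ has both $d/m$ and $(d+1)/m$ among its slopes. By constructibility the same is true at the generic point of some integral curve $C \subset T^{\circ}_u$. Let $(\mu',w)$ be attached to this point. By Proposition \ref{keyprop}(i), $\nu$ has both weights $d/m$ and $(d+1)/m$ on every irreducible constituent of $V_{\QQ_p}$.

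Now fix a $\QQ$-simple factor of $\G^{\mathrm{ad}}$. As $\G$ is a Mumford--Tate group, $\mu$ is non-trivial on some $\Psi$ belonging to this factor. We will show that $c_\Psi(\mu',w) \geq d(d+1)$. Since $d(d+1) = (m^2-1)/4 \geq n$, this will contradict Theorem \ref{critthm}.

Let $\fg_1 \subset \fg_{\QQ_p}$ be the simple ideal with root system $\Psi$. Choose an irreducible constituent $V_1 \otimes V_2$ of $V_{\QQ_p}$, where $V_1$ is a non-trivial irreducible representation of $\fg_1$ and $V_2$ is a representation of the complementary ideal. Since $\mu'$ has only the weights $0$ and $1$ on $V$, it has two eigenvalues on $V_1$ and is scalar on $V_2$. To each weight $\chi$ of $V_1$ we can thus attach a \emph{value} in $\{0,1\}$, namely the weight of $\mu'$ on $V_{1,\chi} \otimes V_2$. We also attach a \emph{slope}, namely the weight of $\nu$ on this space. It is the average of the values over the $w$-orbit of $\chi$. Both slopes $d/m$ and $(d+1)/m$ occur.

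Suppose that we are in case (b). The $w$-orbit of the projection of $\mu'$ to $\fg_1$ then has $l$ or $2l$ elements for some $l \leq r$, and every slope is an average of integers over this orbit. Since $m$ is odd and prime to $d$, it divides $l$, and so $r \geq m$. But then $\dim V_1 \geq \binom{r}{2} \geq \binom{m}{2}$, which is too large.

We are therefore in case (a). Let $\Lambda$ and $\Lambda'$ be $w$-orbits of weights of $V_1$ with slopes $d/m$ and $(d+1)/m$. In the symplectic and orthogonal cases we may and do take $\Lambda' = -\Lambda$. The sizes of these orbits are multiples of $m$. So $\Lambda$ contains at least $d$ weights of value $1$ and at least $d+1$ weights of value $0$, while $\Lambda'$ contains at least $d$ weights of value $0$. As $\Lambda$ is disjoint from $\Lambda'$, it is linearly independent. We get three estimates.
\begin{itemize}
\item[-] The differences $\chi - \chi'$, with $\chi, \chi' \in \Lambda$ of values $1$ and $0$, are distinct roots. So $n_0 \geq d(d+1)$.
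\item[-] The differences $\chi - \chi'$, with $\chi \in \Lambda$ of value $1$ and $\chi' \in \Lambda'$ of value $0$, are negative on $\nu$. They include at least $d^2$, $\binom{d+1}{2}$ or $\binom{d}{2}$ distinct roots in the linear, symplectic and orthogonal cases. So $n_- \geq \binom{d}{2}$.
\item[-] The element $w$ permutes $\Lambda$ cyclically. So $\rk(w - 1 \mid \QQ\Psi) \geq m - 1 = 2d$.
\end{itemize}
Altogether $c_\Psi(\mu',w) \geq \binom{d}{2} + \frac12 d(d+1) + d = d(d+1)$, as required.
\end{proof}

\subsection{Jacobians}

It remains to deduce the results of \S\ref{modulisec}. For $\gamma \geq 2$, let $S_\gamma$ be a scheme of finite type over $\ZZ$ with a surjective \'etale map to the moduli stack of smooth curves of genus $\gamma$. Its fibres over $\ZZ$ have dimension $3\gamma - 3$. Every Jacobian of dimension $\gamma$ over $k$ is a fibre of the relative Jacobian over $S_\gamma$.

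\begin{proof}[Proof of Theorem \ref{jacthm}]
By \eqref{cxig} we have $c(\xi_g) \geq 3g-3$ for $g \geq 9$, with equality at $g = 9$. Apply Theorem \ref{classthm} with $S = S_g$, $\cU = \Spec \ZZ$ and $n = 3g-3$. For $p > p_0$, only finitely many of the $E$-generic isogeny classes with polygon $\xi_g$ contain a Jacobian. By Lemma \ref{existlem} there are infinitely many such classes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{degthm}]
The closure of $Z$ in projective space is cut out set-theoretically by forms of degree $\delta$, and we may bound the number of these forms by the dimension of the space of all such forms. The tuples of forms whose zero set meets $\mathcal{A}_{g,3}$ in dimension at most $n = c(\xi_g)$ make up a constructible subset of an affine space over $\ZZ[1/3]$. Write this subset as a finite disjoint union $\cU$ of locally closed subschemes, and let $S \subset \cU \times \mathcal{A}_{g,3}$ be the universal zero set. By \eqref{cxig}, each $Z$ in the statement lies in some $S_u$. Now apply Theorem \ref{classthm} and Lemma \ref{existlem} as before.
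\end{proof}

\begin{proof}[Proof of Theorem \ref{genusthm}]
A simple abelian variety is an isogeny factor of the Jacobian of the normalization of any irreducible curve on it. Such a curve has genus at least $g$, so for $g \leq 2$ the claim follows from Lemma \ref{existlem}. Suppose that $g \geq 3$. If $2 \leq \gamma \leq (g-1)^2/12$, then $\gamma \leq m^2/12$, and hence
\[ 3\gamma - 3 \leq (m^2-1)/4, \qquad \gamma < m(m-1)/4 . \]
So Theorem \ref{factorthm} applies to the relative Jacobian over the disjoint union of these $S_\gamma$. The primes $p > p_0$ which split completely in $E$ have positive density by Chebotarev's theorem. For each of them, all but finitely many of the classes given by Lemma \ref{existlem} with $\xi = \xi_g$ have the required property.
\end{proof}

\begin{rem}
The proof of Theorem \ref{jacthm} applies equally to other families. For all large $p$ it gives abelian varieties over $\Fpbar$ of dimension $g \geq 6$ isogenous to no hyperelliptic Jacobian (take $n = 2g-1$), and of dimension $g \geq 11$ isogenous to no Prym variety of an \'etale double cover (take $n = 3g$).
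\end{rem}

\end{document}
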